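\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ade}{\mathbb A}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
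\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{On graded Lie algebras and the number of sextic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a number field. This paper shows that $F$ has $O(X^{1+\ep})$ extensions of degree six whose discriminant has norm at most $X$. The exponent $1$ is best possible; the previous exponent over $\QQ$ was $61/32$. The proof joins the gradings of $E_8$ attached to elliptic elements of orders $2$, $3$, and $5$ into one bundle of Lie algebras on an orbifold line. The Galois twists of this bundle are indexed by sextic algebras, and Hecke modifications turn them into orbits that can be counted.
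\end{abstract}

{
\renewcommand{\thefootnote}{}
\footnotetext{MSC: Primary 11R45; Secondary 11R21, 14D23, 17B70}
\footnotetext{Keywords: Counting number fields, graded Lie algebras, parahoric bundles}
}

\tableofcontents

\section{Introduction}

Given a number field $F$, let $N_{F,n}(X)$ be the number of isomorphism classes of degree-$n$ extensions of $F$ whose discriminant has norm at most $X$. A folklore conjecture predicts that $N_{F,n}(X)$ grows linearly in $X$ for each $n\geq 2$. This is known for $n\leq 5$ (see \cite{DH}, \cite{DW}, \cite{CDO}, \cite{Bh05}, \cite{Bh10}, \cite{BSW15}), chiefly by counting orbits in representations that come from graded Lie algebras. For $n=6$ even the exponent has been unknown. Schmidt \cite{Sch} proved that $N_{F,6}(X)\ll X^2$. Over $\QQ$ the exponent was lowered to $39/20+\ep$ in \cite{AGH} and to $61/32+\ep$ in \cite{BSW22}, which is the best bound I know of. (The methods of \cite{EV}, \cite{Cou}, and \cite{LOT} improve on Schmidt's only in much larger degree.) In this paper, I prove that
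\begin{equation}\label{eqn-main}
N_{F,6}(X)\ll_{F,\ep} X^{1+\ep}
\end{equation}
for every number field $F$ and every $\ep>0$ (Theorem \ref{thm-main}). It follows that $N_{F,6}(X)=X^{1+o(1)}$, and that the upper bound in Malle's conjecture \cite{Mal} holds for $S_6$ in its natural action. The method does not give an asymptotic formula.

The gradings used in the proof also appear in Romano's paper \cite{Rom}. There a graded Lie algebra is built functorially from an elliptic automorphism of a root lattice together with finite group data, so that a Galois action on the data yields a form of the Lie algebra. In type $E_8$ there are three such gradings of prime order, namely $2$, $3$, and $5$, and in \cite[Section 6]{Rom} each is matched with its own family of curves. Here we use the three gradings at once. We consider the stack $\cB$ of bundles of Lie algebras of type $E_8$ on a projective line with orbifold points of orders $2$, $3$, and $5$, at which the fibers carry these gradings. The general such bundle is rigid, and a theorem of Borovik \cite{Bv} shows that its automorphism group is $S_6$. Galois descent thus attaches a point $P_K\in\cB(F)$ to each sextic algebra $K$. We show that the anticanonical height of $P_K$ is bounded by a constant times the discriminant of $K$.

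What makes these points countable is that the gradings can be removed by Hecke modifications. These give correspondences
\begin{equation*}
\cB\xleftarrow{\ p\ }\cZ\xrightarrow{\ q\ }\Bun_{E_8}(\PP^1)
\end{equation*}
in which both maps are towers of flag bundles. Bundles on $\PP^1$ have no moduli, so their integral structures can be counted by a volume computation. We choose a point of $\cZ$ above $P_K$ whose heights are small along $p$ and almost nonnegative along $q$. The first property controls that volume, and the second controls the number of points in a fiber of $q$.

Several of the tools are borrowed. The dictionary between orbifold bundles and parahoric bundles is from \cite{BS}. Discriminants are viewed as heights on stacks in \cite{ESZ}, and the use of slopes of the tangent bundle in counting rational points is due to Peyre \cite{Pey}. An affine Weyl group acts on counts of bundles on a surface in \cite{Kap}. The averaging in Section \ref{section-proof} follows \cite{Bh05}.

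\subsection{Structure of the paper}

Section \ref{section-bundle} is algebraic: we define $\cB$, construct the bundles $P_K$, and find integral models for them. In Section \ref{section-heights}, we set up heights and prove the facts we need about rational points on flag varieties. In Section \ref{section-hecke}, we choose a chain of Hecke modifications for each $K$. In Section \ref{section-counting}, we count these chains and prove (\ref{eqn-main}).

\subsection{Conventions and notation}

Let $G$ be the split group of type $E_8$ over $\ZZ[1/30]$, with Lie algebra $\frakg$ and split maximal torus $T$. We identify both the characters and the cocharacters of $T$ with the root lattice $\Lambda$, in which $(\al,\al)=2$ for every root $\al$. Since $G=\Aut(\frakg)$, a $G$-bundle $P$ is the same thing as a bundle $\ad P$ of Lie algebras that is \'etale locally isomorphic to $\frakg$.

We fix a number field $F$ with adele ring $\Ade$. At a finite place $v$, we write $\cO_v$ for the integers of $F_v$ and $Nv$ for the size of the residue field. A \textit{sextic algebra} is an \'etale algebra of degree six, and for such an algebra $K$ over $F$ we write $D_K$ for the norm of its discriminant. We always take $X\geq 3$. Implied constants may depend on $F$, on $\ep$, and on fixed geometric data, but never on $K$ or $X$.

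\section{A bundle of graded Lie algebras}\label{section-bundle}

\subsection{Three gradings}\label{section-gradings}

For $d=2,3,5$, the extended Dynkin diagram of $E_8$ has a node with label $d$ whose removal leaves a diagram of type $D_8$, $A_8$, $A_4\times A_4$ respectively. Let $\omega_d$ be the corresponding fundamental coweight, and let $\theta_d:\mu_d\to G$ be its restriction to $\mu_d$. The centralizer of $\theta_d$ is connected and semisimple of the type just listed. By Kac's classification, any element of order $d$ in $G(\CC)$ with a centralizer of this type is conjugate to $\theta_d(e^{2\pi i/d})$. The gradings of $\frakg$ defined by the $\theta_d$ are those of \cite[Section 6]{Rom}; see also \cite{RLYG}.

Put $(x_2,x_3,x_5)=(0,1,\infty)$, and let $\cC$ be the orbifold curve over $\ZZ[1/30]$ obtained from $\PP^1$ by extracting a $d$th root along each $x_d$. The fiber at $x_d$ of a $G$-bundle on $\cC$ carries an action of $\mu_d$, whose geometric conjugacy class is locally constant in families. Let $\cB$ be the stack of $G$-bundles on $\cC$ for which this class is that of $\theta_d$ for all three $d$. It is a smooth algebraic stack with tangent complex $R\Gamma(\cC,\ad P)[1]$ at $P$. We write $\kappa$ for the determinant of this complex.

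Since $\ad P$ is self-dual and $\dim\frakg^{\theta_d}=240/d$, the Riemann--Roch theorem gives
\begin{equation*}
\chi(\cC,\ad P)=248-\tfrac12(128+168+200)=0.
\end{equation*}
So the tangent complex is locally represented by a square matrix, whose determinant defines a section $\Delta$ of $\kappa$. The locus $\cB^\circ$ where $\Delta\neq0$ is the locus where $H^1(\ad P)=0$. If $P\in\cB(\cO_v)$ has generic fiber in $\cB^\circ$, then
\begin{equation}\label{eqn-delta}
v(\Delta(P))=\len H^1(\cC_{\cO_v},\ad P).
\end{equation}

Let $\cB'\supset\cB^\circ$ be the open substack where $\dim H^1(\ad P)\leq5$. This condition bounds from below the degrees of the quotient line bundles of $\ad P$, which has fixed rank and degree. Hence $\cB'$ is of finite type over $\ZZ[1/30]$. By the usual Quot scheme construction, $\cB'_\QQ$ has the form $[U/\GL_n]$, where $U$ is a smooth, locally closed, invariant subvariety of the projective space of a representation of $\GL_n$. The same holds for any quasi-compact open substack of the stack $\Bun_G$ of $G$-bundles on $\PP^1_\QQ$.

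\subsection{Parahoric bundles}\label{section-parahoric}

Let $I$ be the disjoint union of three copies of the set of nodes of the extended diagram, one for each $x_d$. For $i\in I$, let $\al_i\in\Lambda^3$ be the corresponding simple root, or the negative of the highest root if $i$ is an extending node. Suppose $J\subset I$ omits at least one node from each copy. Then $J$ determines a Bruhat--Tits group scheme over $\PP^1_\QQ$ that equals $G$ away from the $x_d$ and is a standard parahoric at each $x_d$. Let $\cY_J$ be its stack of torsors, and put $\cY=\cY_\emptyset$. We recall the following facts.

\begin{enumerate}
\item[Y1.] Each $\cY_J$ is a smooth, geometrically connected algebraic stack \cite[Proposition 1 and Theorem 2]{Hei}.
\item[Y2.] The stack $\cY_J$ carries a torsor under the product of the reductive quotients of the three parahorics. This group is split, with maximal torus $T^3$ and simple roots $\{\al_j\mid j\in J\}$; let $\Phi_J^+$ be its set of positive roots. The map $\cY\to\cY_J$ is the associated bundle of full flag varieties.
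\item[Y3.] In particular, each $\chi\in\Lambda^3$ gives a line bundle $\cL_\chi$ on $\cY$. We choose signs so that the relative tangent bundle of $\cY\to\cY_J$ has a filtration with quotients $\cL_\al$ for $\al\in\Phi_J^+$. If $(\chi,\al_i)=0$, then $\cL_\chi$ is pulled back from $\cY_{\{i\}}$.
\item[Y4.] If $J_0$ omits just the extending nodes, then $\cY_{J_0}=\Bun_G$. If $J_1$ omits just the node of $\omega_d$ at each $x_d$, then $\cY_{J_1}\simeq\cB_\QQ$.
\end{enumerate}

The last isomorphism is that of \cite{BS}, and it is defined over $\QQ$. Indeed, the coweights $\omega_d$ and the tautological line bundles of the root construction give a bundle $P_{\mathrm{ref}}\in\cB(\QQ)$, and the direct image of $\Aut(P_{\mathrm{ref}})$ on $\PP^1$ is the group scheme attached to $J_1$. Because $\mu_d$ is linearly reductive, any family $P$ in $\cB$ is isomorphic to $P_{\mathrm{ref}}$ \'etale locally on the coarse curve. The isomorphism sends $P$ to the direct image of $\mathrm{Isom}(P_{\mathrm{ref}},P)$.

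We also need two results on torsors over a field of characteristic zero (see \cite{RR}, \cite{Gil}).

\begin{enumerate}
\item[T1.] A torsor on the affine line under a connected reductive group is pulled back from the base field.
\item[T2.] A $G$-bundle on $\PP^1$ that is trivial at a rational point is induced from $\cO(1)$ by some $\nu\in\Lambda$. Its automorphism group is the semidirect product of the centralizer of $\nu$ with a unipotent normal subgroup.
\end{enumerate}

\subsection{The rigid bundle}\label{section-rigid}

Borovik showed that $G(\CC)$ has a subgroup $A$, isomorphic to the alternating group on five letters, whose centralizer is isomorphic to $S_6$ (\cite{Bv}; see also \cite{CG}, \cite{LS}). We fix $A$ and identify its centralizer with $S_6$. In particular $\frakg_\CC^A=0$. By \cite[1.7 and 1.10]{Lus}, this forces the elements of $A$ of orders $2,3,5$ to have centralizers of types $D_8$, $A_8$, $A_4\times A_4$.

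\begin{Lem}\label{lem-tau}
If $\tau\in S_6$ is a transposition, then $\frakg_\CC^\tau$ has type $A_1\times E_7$.
\end{Lem}

\textit{Proof}. The only other possibility for an involution is $D_8$. Suppose this occurs, and let $c\in S_6$ be an element of order $3$ commuting with $\tau$. Then $A\times\langle c\rangle$ lies in the connected group $G^\tau$ and embeds in its adjoint quotient $\mathrm{PSO}_{16}$. Let $\tilde A$ be the preimage of $A$ in $\mathrm{SO}_{16}$. The element $c$ has a unique lift of order $3$, which must commute with $\tilde A$. But the centralizer of $\tilde A$ in $\mathrm O_{16}$ is a product of orthogonal, symplectic, and general linear groups, and it is finite because $\frakg_\CC^A=0$. So it is a $2$-group, a contradiction. \qed

Fix a transposition $\tau$. Let $\mathfrak s$ be the ideal of type $A_1$ in $\frakg_\CC^\tau$, and let $\Pi\simeq\PP^1_\CC$ be its variety of Borel subalgebras. The group $A$ acts on $\mathfrak s$ without nonzero fixed vectors, so it acts faithfully on $\Pi$. This is the icosahedral action, and $[\Pi/A]\simeq\cC_\CC$. Letting $A$ act diagonally on $\Pi\times G$, we obtain a bundle
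\begin{equation*}
P_0=[(\Pi\times G)/A]\in\cB(\CC).
\end{equation*}
Automorphisms of the trivial bundle on $\Pi$ are constant, so $\Aut(P_0)=S_6$. Since $H^1(\Pi,\cO)=0$, we have $P_0\in\cB^\circ(\CC)$. Every point of $\cB^\circ(\CC)$ is rigid, hence open, and $\cB_\CC$ is irreducible by Y1. Thus $P_0$ is the only point of $\cB^\circ(\CC)$ up to isomorphism.

\subsection{Galois descent}

\begin{Prop}\label{prop-descent}
The bundle $P_0$ descends to $\QQ$ together with its action of $S_6$. Hence, for every field $E$ of characteristic zero, twisting $P_0$ gives an equivalence $K\mapsto P_K$ between the groupoid of sextic algebras over $E$ and $\cB^\circ(E)$.
\end{Prop}

\textit{Proof}. The trivial bundle is open in $\Bun_G$, and the fiber of $\cY$ above it is a product of three split flag varieties. This product maps smoothly to $\cB_\QQ$, and its rational points are Zariski dense. So there exists $P'\in\cB^\circ(\QQ)$ that lifts to $\cY(\QQ)$. Then $\cB^\circ_\QQ$ is the classifying stack of $S'=\Aut(P')$, which is a form of $S_6$. It suffices to show that $S'$ is an inner form: as $S_6$ has trivial center, a twist of $P'$ then has constant automorphism group.

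The $\mu_5$-invariants in the fiber of $\ad P'$ at $x_5$ are an inner form of $\mathfrak{sl}_5\times\mathfrak{sl}_5$, so both simple ideals are representations of $S'$ defined over $\QQ$. Over $\CC$, the action comes from the inclusion of $S_6$ in the centralizer of an element of order $5$ in $A$. Thus for one of the two ideals, the map $S_6\to\PGL_5(\CC)$ is nontrivial on the alternating group. Since $H^2(S_6,\ZZ/5\ZZ)=0$, this map lifts to a linear representation, which must be irreducible of degree $5$. The character of such a representation has absolute values $3$ and $1$, in some order, on the two classes of odd involutions. So these classes have traces $8$ and $0$ on the ideal, and the Galois action on $S'(\overline\QQ)$ preserves each of them. An automorphism of $S_6$ that preserves transpositions is inner. \qed

We now write $P_0$ for the descended bundle. We fix a multiple $M$ of $30$ such that $P_0$ and its $S_6$-action extend to a point of $\cB^\circ(\ZZ[1/M])$.

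\subsection{Integral models}

We first extend $P_K$ across a simple zero of the discriminant.

\begin{Lem}\label{lem-extend}
Let $D$ be a regular, integral, noetherian scheme of dimension one, flat over $\ZZ[1/M]$. Let $f$ be a monic sextic polynomial over $D$ whose discriminant is nonzero and has only simple zeros, all of residue characteristic zero. Then the twist of $P_0$ by $f$, defined away from these zeros, extends to a bundle $P\in\cB(D)$. The first direct image of $\ad P$ on $D$ has length at most $1$ at each zero and vanishes elsewhere.
\end{Lem}

\textit{Proof}. We begin by attaching a filtration of $\ad P_0$ to the transposition $\tau$. Let $\mathfrak n\subset\mathfrak b\subset\mathfrak s\otimes\cO_\Pi$ be the tautological bundles of nilradicals and Borel subalgebras, so that $\mathfrak n\simeq\Omega^1_\Pi$ and $\mathfrak b\simeq\cO(-1)^2$. Given $x\in\Pi$, choose a coroot $\al^\vee$ of $\mathfrak s$ that has weight $2$ on $\mathfrak n_x$. It is also a coroot of $\frakg$, and $\al^\vee(-1)=\tau$. Let $\Fil^j_x$ be the sum of its weight spaces in $\frakg_\CC$ of weight at least $j$. This depends only on $\mathfrak n_x$ and defines an $A$-invariant filtration by subbundles. We have $\Fil^3=0$, $\Fil^2=\mathfrak n$, and $\mathfrak b\subset\Fil^0$, and $\Fil^j/\Fil^{j+1}$ is a sum of copies of $\cO(-j)$. Viewing these as bundles on $\cC_\CC$, we get
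\begin{equation}\label{eqn-fil}
\dim H^1(\mathfrak n)=1,\qquad H^1(\mathfrak b)=0,\qquad H^1(\Fil^j/\Fil^{j+1})=0\ \text{ for } j\leq1.
\end{equation}
All of them are defined over $\QQ$. Indeed, the bundle given by $\mathfrak s$ is the unique simple ideal of rank $3$ in $(\ad P_0)^\tau$. The space of maps from $\Omega^1_\cC$ to this bundle is $(\mathfrak s\otimes\mathfrak s)^A$, which is a line, and $\mathfrak n$ is the image of any nonzero such map. By conjugation in $S_6$ we obtain a filtration $\Fil_\tau$ for every transposition $\tau$.

Now let $R$ be the local ring of $D$ at a zero of the discriminant, and let $R'$ be its normalization in the $S_6$-torsor defined by $f$. The inertia group of a maximal ideal $\frakm$ of $R'$ is generated by a transposition $\tau$. Define an $S_6$-equivariant sheaf $\cE'$ on $\cC_{R'}$ by taking its localization at each $\frakm$ to be
\begin{equation*}
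\cE'_\frakm=\sum_j\Fil_\tau^j\otimes_\QQ\,\frakm^{-j}R'_\frakm.
\end{equation*}
\'Etale locally, this is the image of $\ad P_0\otimes R'_\frakm$ under $\al^\vee(s^{-1})$ for a uniformizer $s$. So it is a bundle of Lie algebras locally isomorphic to $\frakg$. The element $\tau$ acts by $(-1)^j$ on $\Fil^j/\Fil^{j+1}$ and by $-1$ on $\frakm/\frakm^2$, so it acts trivially on $\cE'/\frakm\cE'$. Hence $\cE'$ descends to a bundle $\cE$ on $\cC_R$, which gives the required extension.

By (\ref{eqn-fil}), the map $H^1(\mathfrak n)\otimes\frakm^{-2}R'_\frakm\to H^1(\cE'_\frakm)$ is surjective. It kills $H^1(\mathfrak n)\otimes R'_\frakm$, because the inclusion of $\mathfrak n\otimes R'_\frakm$ factors through $\mathfrak b\otimes R'_\frakm$. Thus $H^1(\cE'_\frakm)=H^1(\cE)\otimes_RR'_\frakm$ has length at most $2$. The ramification index is $2$, so $H^1(\cE)$ has length at most $1$. \qed

\begin{Prop}\label{prop-split}
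For every sextic algebra $K$ over $F$, the point $P_K$ lifts to $\cY(F)$.
\end{Prop}

\textit{Proof}. By the proof of Proposition \ref{prop-descent}, this is true for at least one algebra $K'$. The monic polynomials defining a given sextic algebra are Zariski dense among all monic sextics, and a general line meets the discriminant hypersurface transversally. So we may choose $f$ and $f'$ defining $K$ and $K'$ such that $\disc((1-t)f+tf')\in F[t]$ has only simple zeros. Lemma \ref{lem-extend} gives a map $\Spec F[t]\to\cB$ sending $0$ to $P_K$ and $1$ to $P_{K'}$. By Y2 and T1, the fibers of $\cY$ above these two points are isomorphic. \qed

\begin{Prop}\label{prop-local}
Let $v\nmid M$ be a finite place and $K_v$ a sextic algebra over $F_v$. Then $P_{K_v}$ extends to a point $P\in\cB'(\cO_v)$ with $v(\Delta(P))\leq v(\disc K_v)$.
\end{Prop}

\textit{Proof}. The residue characteristic is at least $7$. So $v(\disc K_v)\leq5$, and the maximal order of $K_v$ has the form $\cO_v[x]/(f)$ with $f$ monic. Choose a monic sextic $f'$ over $\cO_v$ with separable reduction such that $h(t)=\disc((1-t)f+tf')$ has only simple zeros over $\overline F_v$. This is possible because a general line through $f$ is transverse to the discriminant. Let $R$ be the localization of $\cO_v[t]$ at the maximal ideal containing $t$, and let $D$ be its punctured spectrum. As $h$ has nonzero reduction, Lemma \ref{lem-extend} gives a $G$-bundle on $\cC_D$.

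Let $\cF$ be the reflexive extension of its adjoint bundle to $\cC_R$, which is regular of dimension three. Then $\cF$ is locally free outside finitely many closed points, and $\cF/t\cF$ is torsion-free on the regular surface $\cC_{\cO_v}$. The double dual $\cE$ of $\cF/t\cF$ is locally free. Since $\GL(\frakg)/G$ is affine, a reduction of a vector bundle to $G$ extends across closed subsets of codimension two. Applying this first on the locally free locus of $\cF$ and then on $\cC_{\cO_v}$, we see that $\cE=\ad P$ for some $P\in\cB(\cO_v)$ extending $P_{K_v}$.

Let $Q=H^1(\cC_R,\cF)$. We have $H^0(\cF/t\cF)=0$, since this module is torsion-free and vanishes over $F_v$. Also $H^2(\cF)=0$. So $t$ acts injectively on $Q$, and $Q/tQ=H^1(\cF/t\cF)$. For a prime $\mathfrak p$ of height one in $R$, the length of $Q_{\mathfrak p}$ is at most the order of $h$ at $\mathfrak p$, by Lemma \ref{lem-extend}. The additivity of multiplicities now gives
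\begin{equation*}
\len Q/tQ=\sum_{\mathfrak p}\len(Q_{\mathfrak p})\len R/(\mathfrak p,t)\leq\len R/(h,t)=v(\disc K_v).
\end{equation*}
The cokernel of $\cF/t\cF\to\cE$ has finite support, so $H^1(\cE)$ is a quotient of $Q/tQ$. This shows that $P\in\cB'(\cO_v)$, and the inequality follows from (\ref{eqn-delta}). \qed

\section{Heights}\label{section-heights}

From now on, stacks and varieties are taken over $F$ unless an integral model is mentioned.

\subsection{Bounded families}

A \textit{normed space} is a finite-dimensional $F$-vector space $V$ with a norm on each $V\otimes F_v$. The norms are Euclidean or Hermitian at infinite places. At finite places they are given by lattices, almost all spanned by one basis of $V$. We square the norms at complex places, so that the product formula holds, and write $\|e\|=\prod_v\|e\|_v$. The degree of $V$ is $-\log\|e\|$ for any nonzero $e\in\det V$.

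Degree is additive when subspaces and quotients are given the induced norms, and a linear isomorphism that does not increase norms does not decrease degree. Intersecting a filtration with a subspace, we deduce the following.

\begin{Lem}\label{lem-subspace}
Let $c\geq0$. If $V$ has a filtration whose quotients are lines of degree at most $c$, then every subspace of $V$ has degree at most $c\dim V$.
\end{Lem}

Let $\cZ$ be an algebraic stack. Fix a morphism $W\to\cZ$ from a variety and a compact set $\Omega\subset W(\Ade)$. A \textit{bounded family} in $\cZ$ is a collection of points $z\in\cZ(F)$, each equipped with a point of $\Omega$ and an isomorphism between the two resulting objects of $\cZ(\Ade)$.

Given a vector bundle $\cV$ on $\cZ$, choose an adelic metric on its pullback to $W$, that is, continuous norms over each $W(F_v)$ which at almost all places agree on integral points with those given by a model. Each fiber $\cV_z$ then becomes a normed space. By compactness, a morphism of vector bundles on $W$ has operator norm at most $c_v$ on $\Omega$, with $c_v=1$ for almost all $v$. Hence, up to $O(1)$, the degrees of $\cV_z$ and its subspaces do not depend on the metric, and degrees are additive in exact sequences of vector bundles.

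We will use three operations, each of which preserves degrees up to $O(1)$.

\begin{enumerate}
\item[B1.] A bounded family can be pushed forward along any morphism $\cZ\to\cZ'$.
\item[B2.] If $\cZ'\to\cZ$ is projective, then the $F$-points of $\cZ'$ above a bounded family form a bounded family. Here we use $W\times_\cZ\cZ'$ and the preimage of $\Omega$.
\item[B3.] If $W'\to W$ is a torsor under $\GL_n$ or under a split connected solvable group, then we may replace $W$ by $W'$. Indeed, the torsor is Zariski locally trivial, so $\Omega$ is the image of a compact subset of $W'(\Ade)$.
\end{enumerate}

In particular, suppose $\cZ=[Z/\Gamma]$ with $\Gamma=\GL_n$. Applying B3 to $W\times_\cZ Z$, we may represent the members of a bounded family by pairs
\begin{equation}\label{eqn-pairs}
(z,g)\in Z(F)\times\Gamma(\Ade),\quad\text{with $gz$ in a fixed compact subset of $Z(\Ade)$}.
\end{equation}
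The norm of a vector $e$ in the fiber of an equivariant bundle at $z$ is then the norm of $ge$ at $gz$. For $\gamma\in\Gamma(F)$, the pairs $(z,g)$ and $(\gamma z,g\gamma^{-1})$ represent the same member.

\subsection{Points on flag varieties}

Let $L$ be a split reductive group with Borel subgroup $B$, and let $\cZ'\to\cZ$ be the $L/B$-bundle attached to an $L$-torsor. Its relative tangent bundle is filtered with quotients $\cL_\al$ indexed by the positive roots. The next lemma is an application of reduction theory.

\begin{Lem}\label{lem-flags}
Let $z$ run over a bounded family in $\cZ$ such that each fiber $\cZ'_z$ has an $F$-point. The following statements hold uniformly in $z$.
\begin{enumerate}
\item[1.] There exists $y\in\cZ'_z(F)$ with $\deg(\cL_\al)_y\leq O(1)$ for all $\al>0$.
\item[2.] Given real numbers $b_\al$, the number of $y\in\cZ'_z(F)$ with $\deg(\cL_\al)_y=b_\al+O(1)$ for all $\al>0$ is $O(\exp\sum_{\al>0}|b_\al|)$.
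\item[3.] If $L/B=\PP^1$ and $y\neq y'$, then $\deg(\cL_\al)_y+\deg(\cL_\al)_{y'}\geq-O(1)$.
\end{enumerate}
\end{Lem}

\textit{Proof}. We may assume $L$ is adjoint. Over $\cZ'$ the torsor reduces to $B$. So it is trivial at $z$, and by B2 and B3 we may assume it is trivial on $W$. The two trivializations differ by some $g\in L(\Ade)$. Let $\mathbb K\subset L(\Ade)$ be the standard maximal compact subgroup, and use $\mathbb K$-invariant metrics on $L/B$. If $y=\gamma B$ with $\gamma\in L(F)$, and $g\gamma\in\mathbb Kb$ with $b\in B(\Ade)$, then $\deg(\cL_\al)_y=\log|\al(b)|$. Part 1 is now the statement that $L(\Ade)$ is the product of a Siegel set and $L(F)$ \cite{Bor}.

For part 2, we may assume that there is at least one such $y$. Choose $a$ in the identity component of the real points of the split torus, embedded diagonally at the infinite places, with $\log|\al(a)|=b_\al+O(1)$. The common kernel of the $|\al|$ in $B(\Ade)$ is compact modulo $B(F)$. So each $y$ has a representative $\gamma$ with $g\gamma=kab$, where $k\in\mathbb K$ and $b$ lies in a fixed compact subset of $B(\Ade)$.

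Let $\Omega_0$ be a compact symmetric neighborhood of $1$ in $L(F\otimes\RR)$, and put $\Omega_1=\Omega_0\cap a\Omega_0a^{-1}$. In exponential coordinates we see that $\vol(\Omega_1)\gg\exp(-\sum|b_\al|)$. By taking a maximal disjoint collection of translates $k\Omega_1$ with $k\in\mathbb K_\infty$, we can cover $\mathbb K_\infty$ by $O(\exp\sum|b_\al|)$ left translates of $\Omega_1^2$. If $y$ and $y'$ have $k_\infty$ and $k'_\infty$ in the same translate, then
\begin{equation*}
\gamma^{-1}\gamma'=b^{-1}(a^{-1}k^{-1}k'a)b'
\end{equation*}
lies in a fixed compact subset of $L(\Ade)$. Since $L(F)$ is discrete, each translate accounts for $O(1)$ points.

For part 3, the points are lines $\ell,\ell'$ in a normed plane $V$, and the two degrees are $\deg V-2\deg\ell$ and $\deg V-2\deg\ell'$. Hadamard's inequality gives $\deg\ell+\deg\ell'\leq\deg V$. \qed

\subsection{The family of sextic algebras}

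We now make the $P_K$ into a bounded family in $\cB'$. After enlarging $M$, we have $\cB'=[W/\GL_n]$ over $\ZZ[1/M]$ with $W$ of finite type. At a finite place $v\nmid M$, we take the model of Proposition \ref{prop-local} and lift it to $W(\cO_v)$. If $K$ is unramified at $v$, we simply take the twist of $P_0$ over $\cO_v$ as the model. At each of the finitely many other places there are only finitely many sextic algebras, and we fix one lift to $W(F_v)$ for each of them.

\begin{Prop}\label{prop-height}
Suppose $D_K\leq X$.
\begin{enumerate}
\item[1.] We have $\deg\kappa_{P_K}\leq\log X+O(1)$.
\item[2.] If $\cV$ is a vector bundle on $\cB'$, then every line in $\cV_{P_K}$ has degree at most $O(\log X)$.
\end{enumerate}
\end{Prop}

\textit{Proof}. Part 1 follows by computing the degree with the section $\Delta$ and using Proposition \ref{prop-local}. For part 2, the restriction of $\cV$ to $\cB^\circ$ is a representation of $S_6$. Choose finitely many homogeneous invariant polynomials $\phi_j$, of degrees $n_j>0$, whose only common zero is the origin. For some $m\geq0$, each $\Delta^m\phi_j$ extends to a section of $\kappa^m\otimes\mathrm{Sym}^{n_j}\cV^*$ on $\cB'$. Given a nonzero $e\in\cV_{P_K}$, pick $j$ with $\phi_j(e)\neq0$. Then $\|\Delta^m\phi_j(e)\|\ll\|e\|^{n_j}$, and so $n_j\deg(Fe)\leq m\deg\kappa_{P_K}+O(1)$. \qed

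\section{Hecke modifications}\label{section-hecke}

\subsection{Chains}

Given a word $\bi=(i_1,\dots,i_r)$ in $I$, let
\begin{equation*}
\cZ_\bi=\cY\times_{\cY_{\{i_1\}}}\cY\times_{\cY_{\{i_2\}}}\dots\times_{\cY_{\{i_r\}}}\cY.
\end{equation*}
We call a point $(y_0,\dots,y_r)$ of this stack a \textit{chain} of type $\bi$. Let $p:\cZ_\bi\to\cB$ send a chain to the image of $y_0$, and let $q:\cZ_\bi\to\Bun_G$ send it to the image of $y_r$. Each map is a tower consisting of one flag bundle and $r$ bundles with fiber $\PP^1$: for $p$ we choose $y_0,\dots,y_r$ in order, and for $q$ in reverse order. By Y3, the relative tangent bundles have filtrations with the following quotients:
\begin{align*}
\cT_p:&\quad(\cL_\al)_{y_0}\ \ (\al\in\Phi^+_{J_1}),\qquad(\cL_{\al_{i_k}})_{y_k}\ \ (1\leq k\leq r);\\
\cT_q:&\quad(\cL_\al)_{y_r}\ \ (\al\in\Phi^+_{J_0}),\qquad(\cL_{\al_{i_k}})_{y_{k-1}}\ \ (1\leq k\leq r).
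\end{align*}
By B2, the $F$-rational chains of type $\bi$ above the points $P_K$ form a bounded family. We call the degrees of the lines in the first row the \textit{forward degrees} of the chain, and those in the second row its \textit{backward degrees}.

\begin{Lem}\label{lem-moderate}
Consider chains $z$ of type $\bi$ above points $P_K$ with $D_K\leq X$, whose forward degrees are at most $O(1)$. If $\cV$ is a vector bundle on $p^{-1}(\cB')$, then every line in $\cV_z$ has degree at most $O(\log X)$. In particular, if $\cV$ is a line bundle, then $|\deg\cV_z|\ll\log X$.
\end{Lem}

\textit{Proof}. The relative anticanonical bundle of each stage of the tower $p$ is relatively ample and has degree at most $O(1)$ at $z$. A product of suitable positive powers of these is a $p$-ample line bundle $\mathcal A$ on $p^{-1}(\cB')$ with $\deg\mathcal A_z\leq O(1)$. For large $m$, the sheaf $\cV'=p_*(\cV^*\otimes\mathcal A^m)$ is a vector bundle that generates $\cV^*\otimes\mathcal A^m$. So $\cV$ is a subbundle of $p^*(\cV')^*\otimes\mathcal A^m$, and Proposition \ref{prop-height} applies. For the last claim, apply this to both $\cV$ and $\cV^*$. \qed

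\subsection{Choosing a chain}

For $i\in I$, let $s_i$ be the linear reflection of $\Lambda^3\otimes\RR$ in $\al_i$, and define
\begin{equation*}
\phi_i(\lam)=\begin{cases}s_i\lam&\text{if }(\al_i,\lam)\geq0,\\ \lam&\text{otherwise.}\end{cases}
\end{equation*}
The map $\phi_i$ does not increase distances. We call $\lam$ \textit{dominant} if $(\al,\lam)\geq0$ for all $\al\in\Phi^+_{J_0}$. The following lemma is a familiar property of weights of level zero (cf. \cite[Section 1]{AK}); we include the short proof.

\begin{Lem}\label{lem-fold}
There is an integer $r_0$ such that every $\lam\in\Lambda^3\otimes\RR$ is carried to a dominant vector by a composite of at most $r_0$ of the maps $\phi_i$.
\end{Lem}

\textit{Proof}. Choose $u$ in the finite Weyl group such that $u^{-1}\lam$ is dominant, and let $\rho\in\Lambda^3$ be half the sum of $\Phi^+_{J_0}$. Let $(i_1,\dots,i_r)$ be a reduced word for the element $x\mapsto u(x-\rho)$ of the affine Weyl group. Its length is bounded, as there are finitely many $u$.

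Put $\beta=s_{i_1}\cdots s_{i_{k-1}}\al_{i_k}$. Since the word is reduced, some affine root $\beta+m$ is positive on the fundamental alcove $\mathfrak A$ and negative on $u\mathfrak A-u\rho$. Roots have absolute value less than $1$ on $\mathfrak A$ and on $u\mathfrak A$. It follows that $m\geq0$ and then that $(\beta,u\rho)>-1$. So $u^{-1}\beta$ is a positive root, and
\begin{equation*}
(\al_{i_k},s_{i_{k-1}}\cdots s_{i_1}\lam)=(\beta,\lam)\geq0.
\end{equation*}
This holds for all $k$, so $\phi_{i_r}\cdots\phi_{i_1}(\lam)=s_{i_r}\cdots s_{i_1}\lam=u^{-1}\lam$. \qed

\begin{Prop}\label{prop-chain}
Let $\ep>0$. There is a finite set of words with the following property. If $X$ is sufficiently large and $D_K\leq X$, then there is an $F$-rational chain above $P_K$, whose type is one of these words, such that
\begin{enumerate}
\item[1.] its forward degrees are at most $O(1)$, and
\item[2.] the sum of the absolute values of its backward degrees is at most $\deg\cT_q+\ep\log X$.
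\end{enumerate}
\end{Prop}

\textit{Proof}. Choose the metrics on the $\cL_\chi$ to be multiplicative in $\chi$, and attach to each term $y$ of a chain the vector $\lam(y)\in\Lambda^3\otimes\RR$ with $(\chi,\lam(y))=\deg(\cL_\chi)_y$. By Proposition \ref{prop-split} and part 1 of Lemma \ref{lem-flags}, there is $y_0\in\cY(F)$ above $P_K$ with forward degrees at most $O(1)$. By Lemma \ref{lem-moderate} for the empty word, $|\lam(y_0)|\leq c_0\log X$, where $c_0$ does not depend on $\ep$.

Suppose we have a chain ending in $y$, and put $\lam=\lam(y)$. We define a \textit{move at $i$} as follows. If $(\al_i,\lam)<0$, do nothing. Otherwise, extend the chain by an $F$-point $y'$ in the fiber of $\cY\to\cY_{\{i\}}$ through $y$ with $(\al_i,\lam(y'))\leq O(1)$. Such a point exists by Lemma \ref{lem-flags}. Moves preserve property 1, and they ensure that each backward degree $\deg(\cL_{\al_{i_k}})_{y_{k-1}}$ is at least $-O(1)$.

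Let $\lam'$ be the vector attached to the end of the chain after the move. We claim that
\begin{equation}\label{eqn-drop}
|\lam'-\phi_i(\lam)|^2\leq|\lam|^2-|\lam'|^2+O(\log X).
\end{equation}
This is clear if we did nothing, so suppose $a=(\al_i,\lam)\geq0$. By Y3, $\lam'-\lam$ is within $O(1)$ of $\RR\al_i$. We also have $(\al_i,\lam')\geq-a-O(1)$, trivially if $y'=y$ and by part 3 of Lemma \ref{lem-flags} otherwise. So $\lam'$ is within $O(1)$ of a vector $\lam''\in\lam+\RR\al_i$ for which $a''=(\al_i,\lam'')$ lies in $[-a,0]$. For this vector,
\begin{equation*}
|\lam''-s_i\lam|^2=\tfrac12(a+a'')^2\leq\tfrac12(a+a'')(a-a'')=|\lam|^2-|\lam''|^2.
\end{equation*}
All of these vectors have length $O(\log X)$ by Lemma \ref{lem-moderate}, and (\ref{eqn-drop}) follows.

A \textit{round} consists of choosing a sequence of at most $r_0$ indices for the current vector $\lam$, as in Lemma \ref{lem-fold}, and making the moves at these indices in order. Perform $n$ rounds, where $n$ will depend only on $\ep$. Only finitely many words can occur, so all implied constants are uniform. Summing (\ref{eqn-drop}) over all moves, we find that the squares of the errors $|\lam'-\phi_i(\lam)|$ add up to at most $2c_0^2(\log X)^2$ for large $X$. So in some round the errors themselves add up to at most $\eta\log X$, where $\eta=c_0\sqrt{2r_0/n}$.

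Stop the chain at the end of that round. Since the $\phi_i$ do not increase distances, the last vector $\lam(y_r)$ is within $\eta\log X$ of a dominant vector. So each of the $360$ backward degrees $\deg(\cL_\al)_{y_r}$ is at least $-\sqrt2\,\eta\log X-O(1)$. The sum of the absolute values of all the backward degrees is therefore at most $\deg\cT_q+720\sqrt2\,\eta\log X+O(1)$. Taking $n$ large gives property 2. \qed

\section{Counting sextic algebras}\label{section-counting}

\subsection{A volume estimate}\label{section-volume}

Let $\Gamma=\GL_n$, let $V$ be a representation of $\Gamma$, and let $u_0\in\PP(V)(F)$. Assume that the stabilizer $H$ of $u_0$ is the semidirect product of a split connected reductive group with a unipotent normal subgroup. Let $Y$ be the orbit of $u_0$, and give its tangent bundle the metric induced by the standard metric on $\PP(V)$. Fix a nonzero $\xi\in\det T_{u_0}Y$, and for $g\in\Gamma(\Ade)$ put
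\begin{equation*}
\delta(g)=-\log\|g\xi\|.
\end{equation*}
Thus $\delta(g)$ is the degree of $T_{u_0}Y$ for the norms defined by the pair $(u_0,g)$.

Fix a compact set $\Omega_\Gamma\subset\Gamma(\Ade)$ and a constant $c>0$. Let $R_X$ be the set of products $ba\gamma$ such that
\begin{itemize}
\item $b\in\Omega_\Gamma$;
\item $a$ is a real diagonal matrix with diagonal entries in $[X^{-c},X^c]$, embedded at the infinite places;
\item $\gamma\in\Gamma(F)$, and $\gamma u_0$ has Weil height at most $X^c$.
\end{itemize}
Both $R_X$ and $\delta$ are invariant under right multiplication by $H(F)$.

\begin{Lem}\label{lem-volume}
We have
\begin{equation*}
\int_{R_X/H(F)}e^{-\delta(g)}\,dg\ll(\log X)^{O(1)}.
\end{equation*}
\end{Lem}

\textit{Proof}. Let $H'$ be the common kernel of the characters of $H$. Then $H/H'$ is a split torus, and $H'$ has no nontrivial characters. By Chevalley's theorem, $H'$ is the stabilizer of a vector in some representation of $\Gamma$. Decomposing this vector under $H/H'$, we obtain eigenvectors $e_j$ of $H$ whose characters $\chi_j$ generate the character group of $H$. Fix a model of $Y$. We claim that there is a constant $c'$ such that every $g\in R_X$ satisfies
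\begin{equation}\label{eqn-conditions}
\bigl|\log\|ge_j\|\bigr|\leq c'\log X\ \text{ for all }j,\qquad g_vu_0\in Y(\cO_v)\ \text{ whenever }Nv>X^{c'}.
\end{equation}
Write $g=ba\gamma$. The number $\|\gamma e_j\|$ is the height of the image of $\gamma u_0$ under a fixed morphism from $Y$ to a projective space, so it lies between $1$ and $X^{O(1)}$. This gives the first condition. For the second, fix homogeneous forms defining $\overline Y\setminus Y$. One of them is nonzero at $\gamma u_0$, and by the product formula it can vanish at the reduction of $\gamma u_0$ modulo $v$ only if $Nv\leq X^{O(1)}$. This proves the claim.

Let $\mu_v$ be the measure on $Y(F_v)$ defined by the metric, and let $m=\dim Y$. On the unit polydisc of a standard affine chart, $\mu_v$ is bounded by a constant times the sum of the pullbacks of Haar measure under the coordinate projections to $F_v^m$. At finite places the constant is $1$. The fibers of these projections have boundedly many isolated points, uniformly in $v$. Hence $\mu_v(Y(F_v))$ is finite, and at a finite place each residue class has measure $O((Nv)^{-m})$. The boundary $\overline Y\setminus Y$ has $O((Nv)^{m-1})$ points modulo $v$, while $\mu_v(Y(\cO_v))\to1$ as $Nv\to\infty$. So if we rescale to make $\mu_v(Y(\cO_v))=1$ for almost all $v$, then
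\begin{equation}\label{eqn-localvol}
\mu_v(Y(F_v))\leq1+O(1/Nv).
\end{equation}

Let $\mu=\prod_v\mu_v$. A left-invariant volume form on $\Gamma$ is, at $g$, the product of the form dual to $g\xi$ on $Y$ and a left-invariant form on the fiber $gH$. By Lang's theorem, $Y(\cO_v)=\Gamma(\cO_v)u_0$ for almost all $v$. Hence, for a suitable left Haar measure on $H(\Ade)$, the integral in the lemma equals
\begin{equation*}
\int_{\Gamma(\Ade)u_0}\vol\{h\in H(\Ade)/H(F)\mid gh\in R_X\}\,d\mu(gu_0).
\end{equation*}
Since $\|ghe_j\|=|\chi_j(h)|\,\|ge_j\|$, the first condition in (\ref{eqn-conditions}) confines each $\log|\chi_j(h)|$ to an interval of length $2c'\log X$. Write $h=a'h'$, with $a'$ in a real torus and $h'$ in the common kernel $H(\Ade)^1$ of the $|\chi_j|$. Left Haar measure is $da'\,dh'$, and $H(\Ade)^1/H(F)$ has finite volume \cite{Bor}. So the integrand is $\ll(\log X)^{O(1)}$. By the second condition in (\ref{eqn-conditions}) and by (\ref{eqn-localvol}), its support has measure
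\begin{equation*}
\ll\prod_{Nv\leq X^{c'}}\bigl(1+O(1/Nv)\bigr)\ll(\log X)^{O(1)}.
\end{equation*}
This proves the lemma. \qed

\subsection{From chains to orbits}\label{section-orbits}

Fix $\ep>0$, and for each $K$ with $D_K\leq X$ choose a chain as in Proposition \ref{prop-chain}. In this subsection we consider those $K$ whose chain has a given type $\bi$. Choose a quasi-compact open substack $[U/\Gamma]$ of $\Bun_G$ containing $q(p^{-1}(\cB'))$, with $\Gamma=\GL_n$ and $U\subset\PP(V)$ as in Section \ref{section-gradings}. Put
\begin{equation*}
Z=\cZ_\bi\times_{\Bun_G}U.
\end{equation*}
Then $[Z/\Gamma]$ is open in $\cZ_\bi$, and the projection $Z\to U$, which we also denote by $q$, is a tower of flag bundles. We represent the chain of $K$ by a pair $(z_K,g_K)$ as in (\ref{eqn-pairs}).

The $G$-bundle on $\PP^1_F$ given by $q(z_K)$ has a Borel reduction at $x_2$, so it is trivial at that point. By T2 it is induced by some $\nu\in\Lambda$, and only finitely many $\nu$ occur in $[U/\Gamma]$. We restrict further to those $K$ with a given $\nu$. After translating by $\Gamma(F)$, we may then assume that $q(z_K)$ is a fixed point $u_0\in U(F)$. By T2, its stabilizer $H$ satisfies the hypothesis of Section \ref{section-volume}, and we use the notation of that section.

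\begin{Prop}\label{prop-key}
For suitable $\Omega_\Gamma$ and $c$, we have $g_K\in R_X$. Moreover,
\begin{equation*}
\delta(g_K)+\deg\cT_q\leq\log X+O(1),
\end{equation*}
where the degree is taken at $(z_K,g_K)$.
\end{Prop}

\textit{Proof}. By reduction theory for $\GL_n$, we can write $g_K=ba\gamma$, with $b$ in a fixed compact set, $a$ a positive real diagonal matrix, and $\gamma\in\Gamma(F)$. The standard representation of $\Gamma$ defines a vector bundle on $[U/\Gamma]$. In its fiber, the images under $\gamma^{-1}$ of the coordinate lines have degrees $-\log|a_{jj}|+O(1)$. Lemma \ref{lem-moderate}, applied to this bundle and its dual, shows that $|\log a_{jj}|\ll\log X$. The same lemma, applied to $\cO_{\PP(V)}(1)$, then shows that $\gamma u_0$ has height $X^{O(1)}$. So $g_K\in R_X$.

Let $\cT'$ be the relative tangent bundle of the smooth map $Z\to\cB$. We have equivariant exact sequences
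\begin{equation*}
0\to\mathfrak{gl}_n\otimes\cO_Z\to\cT'\to\cT_p\to0,\qquad 0\to\cT_q\to\cT_Z\to q^*\cT_U\to0.
\end{equation*}
Also $\det\cT_Z\simeq\det\cT'\otimes\kappa$, and $\det\mathfrak{gl}_n$ is the trivial representation. Taking degrees at $(z_K,g_K)$ gives
\begin{equation}\label{eqn-canonical}
\deg T_{u_0}U+\deg\cT_q=\deg\cT_p+\deg\kappa+O(1).
\end{equation}

Because the tangent complex of $\cB$ vanishes at $P_K$, the natural map $\cT'\to\cT_Z$ is an isomorphism at $z_K$. So $\cT'\to q^*\cT_U$ is surjective at $z_K$, and it carries $\mathfrak{gl}_n$ onto $T_{u_0}Y$. We obtain a surjection
\begin{equation*}
(\cT_p)_{z_K}\to T_{u_0}U/T_{u_0}Y.
\end{equation*}
Since it is induced by a fixed morphism of vector bundles, its operator norms are at most $c_v$, with $c_v=1$ for almost all $v$. The forward degrees are at most $O(1)$, so its kernel has degree at most $O(1)$ by Lemma \ref{lem-subspace}. Hence
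\begin{equation*}
\deg T_{u_0}U-\delta(g_K)\geq\deg\cT_p-O(1).
\end{equation*}
Subtracting this from (\ref{eqn-canonical}) gives $\delta(g_K)+\deg\cT_q\leq\deg\kappa+O(1)$, and Proposition \ref{prop-height} completes the proof. \qed

\subsection{The main theorem}\label{section-proof}

\begin{theorem}\label{thm-main}
Let $F$ be a number field and $\ep>0$. The number of isomorphism classes of sextic algebras $K$ over $F$ with $D_K\leq X$ is $O_{F,\ep}(X^{1+\ep})$. In particular,
\begin{equation*}
\lim_{X\to\infty}\frac{\log N_{F,6}(X)}{\log X}=1.
\end{equation*}
\end{theorem}

\textit{Proof}. We may assume $X$ is large. Sort the algebras according to the type $\bi$ of their chain, the cocharacter $\nu$, and the integer parts of the backward degrees. By Lemma \ref{lem-moderate}, there are $\ll(\log X)^{O(1)}$ classes. Fix a class $\mathcal K$, and use the notation of Section \ref{section-orbits}. There is a real number $t$ such that $\deg\cT_q=t+O(1)$ for all $K\in\mathcal K$.

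Fix a compact neighborhood $\Theta$ of $1$ in $\Gamma(\Ade)$. For $g\in\Gamma(\Ade)$, let $m(g)$ be the number of pairs $(K,h)\in\mathcal K\times H(F)$ with $gh\in\Theta g_K$. Since $\Gamma(\Ade)$ is unimodular, unfolding gives
\begin{equation}\label{eqn-unfold}
\int_{\Gamma(\Ade)/H(F)}m(g)\,dg=|\mathcal K|\vol(\Theta).
\end{equation}
After replacing $\Omega_\Gamma$ by $\Theta\Omega_\Gamma$, the function $m$ is supported on $R_X$.

Suppose $(K,h)$ is counted by $m(g)$. Then $hz_K$ is an $F$-point of $q^{-1}(u_0)$, and the pair $(hz_K,g)$ is equivalent to $(z_K,bg_K)$ for some $b\in\Theta$. Such pairs form a bounded family. As $\Theta$ is compact, their degrees agree up to $O(1)$ with those of $(z_K,g_K)$, and $\delta(g)=\delta(g_K)+O(1)$.

The point $hz_K$ determines $K$, because its image in $\cB(F)$ is $P_K$. It also determines $h$ up to at most $720$ choices: since $p$ is representable, the stabilizer of $z_K$ in $\Gamma$ embeds in $\Aut(P_K)$. So $m(g)$ is at most $720$ times the number of $z\in q^{-1}(u_0)(F)$ for which $(z,g)$ has the backward degrees of the class $\mathcal K$, up to $O(1)$. We bound this number by applying part 2 of Lemma \ref{lem-flags} to each stage of the tower $q$. Using property 2 of Proposition \ref{prop-chain} and then Proposition \ref{prop-key}, we find that whenever $m(g)\neq0$,
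\begin{equation*}
m(g)\ll X^\ep e^{t}\ll X^{1+\ep}e^{-\delta(g)}.
\end{equation*}
Now (\ref{eqn-unfold}) and Lemma \ref{lem-volume} give $|\mathcal K|\ll X^{1+\ep}(\log X)^{O(1)}$. Summing over the classes proves the upper bound, as $\ep$ was arbitrary.

Finally, a fixed cubic extension of $F$ has $\gg X$ quadratic extensions $K$ with $D_K\leq X$ once $X$ is large (see, e.g., \cite{DW}), and each sextic field arises from at most six of them. Thus $N_{F,6}(X)\gg X$, and the limit follows. \qed

\end{document}
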